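# The congruence subgroup problem in degree two and the Schur multiplier of $\mathrm{SL}_2(\mathbb Z[1/m])$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine $H_2(\mathrm{SL}_2(\mathbb Z[1/m]),\mathbb Z)$ in all remaining cases. The computation follows from a degree-two analogue of Serre's congruence subgroup theorem, which applies to every subgroup of finite index once two primes are inverted. The main input is the abelian part of Serre's congruence subgroup conjecture. We prove it for all higher rank groups over number fields that satisfy the Margulis–Platonov property, including the anisotropic groups $\mathrm{SL}_1(D)$.

## 1. Introduction

### Previous results

Hutchinson [Hu] proved that $H_2(\mathrm{SL}_2(\mathbb Z[1/m]),\mathbb Z)\cong\mathbb Z\oplus\bigoplus_{p\mid m}\mathbb F_p^\times$ when $6\mid m$. He did so by embedding this group in $H_2(\mathrm{SL}_2(\mathbb Q),\mathbb Z)=K_2(2,\mathbb Q)$.

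For prime $m$ the group was computed by Adem and Naffah [AN], and its rank grows linearly with $m$. Mirzaii, Ramos and Verissimo [MRV] computed it when $m$ is divisible by one of $2,3,5,7,13$. These are the primes $p$ for which $X_0(p)$ has genus zero. The other cases are the subject of their Conjecture 7.3; see also [APRV].

The difficulty is to show that the classes coming from cusp forms die *integrally* when a second prime is inverted. Rationally this follows from [BFG].

Serre's congruence subgroup conjecture is open for several families of anisotropic groups, including the norm one groups of quaternion division algebras. For these groups it is known when a set of primes of positive density is inverted [Ra]. Its abelian part is closely tied to Ihara's lemma [CV, §4.1]. For Shimura curves, Ihara's lemma is known at non-Eisenstein maximal ideals under further hypotheses [DT, MS].

### New results

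**Theorem A.** *Let $m$ have at least two distinct prime factors. The Hilbert symbols at the primes $v\nmid m$ give an exact sequence*
$$0\to H_2(\mathrm{SL}_2(\mathbb Z[1/m]),\mathbb Z)\to K_2(2,\mathbb Q)\to\bigoplus_{v\nmid m}\mu(\mathbb Q_v).$$
*Consequently $H_2(\mathrm{SL}_2(\mathbb Z[1/m]),\mathbb Z)$ is isomorphic to $\mathbb Z\oplus\bigoplus_{p\mid m}\mathbb F_p^\times$ if $m$ is even. If $m$ is odd, it is isomorphic to*
$$\mathbb Z\oplus\Big\{(a_p)\in\bigoplus_{p\mid m}\mathbb F_p^\times:\ \prod_{p\mid m}\Big(\frac{a_p}{p}\Big)=1\Big\}.$$

For example, $m=11\cdot17$ gives $\mathbb Z\oplus\mathbb Z/80$. Together with [AN], the theorem covers every $m$.

For a subring $R\subset\mathbb Q$, let $\Gamma(R,N)$ be the principal congruence subgroup of $\mathrm{SL}_2(R)$ of level $N$. Levels are always prime to the primes inverted in $R$. For an abelian group $\mathcal M$ with trivial action, put
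$$\bar H^j(R,\mathcal M)=\varinjlim_N H^j(\Gamma(R,N),\mathcal M).$$
The group $\mathrm{GL}_2(\mathbb Q)$ acts on this by conjugation. In degree one, with finite coefficients, it is the group of homomorphisms from the congruence kernel to $\mathcal M$. So the next theorem is the degree-two analogue of the centrality of that kernel. Write $\mathbb A^m$ for the finite adeles away from $m$.

**Theorem B.** *Let $m$ have at least two distinct prime factors, and let $\mathcal M$ be finite or $\mathbb Q/\mathbb Z$. Then $\mathrm{SL}_2(\mathbb Q)$ acts trivially on $\bar H^2(\mathbb Z[1/m],\mathcal M)$.*

*Moreover, let $\Gamma\subset\mathrm{SL}_2(\mathbb Z[1/m])$ have finite index, with closure $\hat\Gamma$ in $\mathbf G=\mathrm{SL}_2(\mathbb A^m)$. With coefficients in $\mathcal M$, and continuous cohomology for $\mathbf G$ and $\hat\Gamma$, there is an exact sequence*
$$0\to H^2(\mathbf G)\to H^2(\mathrm{SL}_2(\mathbb Q))\oplus H^2(\hat\Gamma)\to H^2(\Gamma)\to H^3(\mathbf G)\to H^3(\mathrm{SL}_2(\mathbb Q))\oplus H^3(\hat\Gamma).$$

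Now let $G$ be an absolutely almost simple, simply connected group over a number field $F$. Let $\mathcal A$ be the set of finite places at which $G$ is anisotropic. Let $S$ be a finite set of places which contains the archimedean ones, is disjoint from $\mathcal A$, and satisfies
$$\operatorname{rk}_SG:=\sum_{v\in S}\operatorname{rk}_{F_v}G\ge2.$$
Serre conjectured that the $S$-congruence kernel $C$ is central and finite.

The Margulis–Platonov property (MP) says that every noncentral normal subgroup of $G(F)$ is the preimage of an open normal subgroup of $G_{\mathcal A}=\prod_{v\in\mathcal A}G(F_v)$. It is known for $\mathrm{SL}_1(D)$ with $D$ any central simple algebra; see the references in [Ra]. A proof for all $G$ is given in the preprint [OAI]. Theorems A and B use only the quaternion case, due to Margulis [Mar].

**Theorem C.** *Let $C^{ab}=C/\overline{[C,C]}$.*

1. *For every $v\notin S\cup\mathcal A$, the group $G(F_v)$ acts trivially on $C^{ab}$.*
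2. *If $G$ satisfies (MP), then $C^{ab}$ is central and finite.*
3. *If $G=\mathrm{SL}_1(D)$, then $|C^{ab}|$ divides $|\mu(F)|$. If in addition $S$ contains a finite place, then $C^{ab}=1$. In that case every homomorphism from an $S$-congruence subgroup to a finite solvable group has congruence kernel.*

We do not prove that $C$ itself is finite, and we prove Theorem B only over $\mathbb Q$.

### Method

To prove Theorem C, we evaluate a Hecke translate of a homomorphism $\Gamma\to\mathbb F_\ell$ at an element $\gamma$. Higher rank supplies an independent element commuting with $\gamma$. At suitable primes it makes all terms outside one apartment cancel. The auxiliary primes are chosen in the manner of Kolyvagin and Taylor–Wiles. The cancellation resembles the Brauer homomorphism of [TV], and the use of generic tori follows Prasad and Rapinchuk.

For Theorem B, the reduction of modular curves at an auxiliary prime, as in [Ri90], turns a degree-two class for $\mathrm{SL}_2$ into a degree-one class for a quaternion algebra. A theorem of Matthiesen then permits a calculation with Dennis–Stein type symbols. As in [Se70], we finish by showing that one diagonal matrix acts trivially.

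Throughout, $\ell$ is an arbitrary prime and $k=\mathbb F_\ell$. Standard facts about algebraic groups can be found in [PlR].

## 2. Proof of Theorem C

Put $\mathbf G=G(\mathbb A_F^S)$. By strong approximation, $G(F)$ is dense in $\mathbf G$. The $S$-arithmetic completion $\hat G$ of $G(F)$ sits in an exact sequence $1\to C\to\hat G\to\mathbf G\to1$. The group $\operatorname{Hom}(C,k)$ is the direct limit of the groups $\operatorname{Hom}(\Gamma,k)$ over congruence subgroups $\Gamma$.

Fix a compact open subgroup $K=\prod K_v$ of $\mathbf G$, put $\Gamma=G(F)\cap K$, and fix a homomorphism $c:\Gamma\to k$.

Let $X=\mathbf G/K$, with base point $o$. Every $x\in X$ equals $go$ for some $g\in G(F)$. If $\gamma\in G(F)$ fixes $x$, put $c(\gamma,x)=c(g^{-1}\gamma g)$. This does not depend on the choice of $g$, and
$$c(g\gamma g^{-1},gx)=c(\gamma,x)\qquad\text{for all }g\in G(F).\tag{1}$$
The translate of $c$ by $a\in\mathbf G$ is represented by $c(\,\cdot\,,ao)$.

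For a finite $K$-stable set $Z\subset X$, define the Hecke translate
$$([Z]c)(\gamma)=\sum_{x\in\langle\gamma\rangle\backslash Z}c(\gamma^{n_x},x),$$
where $n_x$ is the length of the orbit of $x$. This is the usual formula for the transfer, so $[Z]c:\Gamma\to k$ is a homomorphism. If $\gamma$ fixes $ao$, then $([Z]c)(\gamma,ao)$ is the same sum taken over $aZ$.

### 2.1 Good elements

Let $W$ be the absolute Weyl group and let $L/F$ be a finite extension. Call $\gamma\in\Gamma$ *good over $L$* if it is regular semisimple of infinite order and its centralizer $T$ satisfies two conditions:

- $\operatorname{rk}_ST\ge2$;
- the image of $\operatorname{Gal}(\bar F/L)$ in $\operatorname{Aut}X^*(T)$ contains $W$.

Then $X^*(T)_{\mathbb Q}$ is a nontrivial absolutely irreducible Galois module. By Dirichlet's theorem for tori, $\Gamma\cap T(F)$ has rank $\operatorname{rk}_ST\geq2$. So it contains an element $\delta$ such that $\gamma,\delta$ are multiplicatively independent.

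**Lemma 2.1.** *Every coset of a finite index subgroup $\Gamma'\subset\Gamma$ contains an element that is good over $L$.*

*Proof.* We may assume that $L/F$ is Galois and splits $G$. By [PR09, Theorem 3.1], the Galois condition holds once $T$ lies in prescribed local conjugacy classes at sufficiently many places $u$ split in $L$. These places can be chosen freely. The closure of $\Gamma'$ contains $K_u$ for almost all $u$, and each local condition defines a nonempty open subset of $K_u$. After shrinking $\Gamma'$ and the coset, we may therefore assume that all elements of the coset are regular semisimple and satisfy the Galois condition.

Let $v\in S$ be a place where $G$ is isotropic. Let $d_v$ be the dimension of the unipotent radical of a minimal $F_v$-parabolic. For $\gamma$ in a maximal $F_v$-torus $T$, the roots with $|\alpha(\gamma)|_v\ge1$ define an $F_v$-parabolic containing $T$. It is minimal exactly when $\gamma$ is *proximal* on $\bigwedge^{d_v}\mathfrak g$, meaning that one simple eigenvalue is strictly largest in absolute value. In that case $T$ contains a maximal $F_v$-split torus and $\gamma$ has infinite order. So it suffices to find an element of the coset that is proximal at all these $v$.

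By weak approximation, choose an $F$-anisotropic maximal torus $T_0$ containing a maximal split torus at every $v\in S$. The group $\Gamma'\cap T_0(F)$ is cocompact in $\prod_{v\in S}T_0(F_v)$. It therefore contains an element $\eta$ that is proximal at all the places in question.

After rescaling, $\eta^n$ converges on $\bigwedge^{d_v}\mathfrak g$ to a rank one projector $P_v$. By Zariski density, choose $\gamma_1$ in the coset with $\operatorname{tr}(\gamma_1P_v)\ne0$ for each $v$. Then $\gamma_1\eta^n$ is proximal at each $v$ for large $n$. ∎

### 2.2 Hecke operators on a torus

Let $\gamma$ be good, with centralizer $T$, splitting field $E$ and cocharacter lattice $Y$. By (1), $f_c(t)=c(\gamma,to)$ is a function on the finite abelian group
$$\mathrm{Cl}(T)=T(F)\backslash T(\mathbb A_F^S)/(K\cap T(\mathbb A_F^S)).$$

For $\mu\in Y$, the map $e\mapsto N_{E/F}\,\mu(e)$ gives a homomorphism $r_\mu:\mathbb A_E^\times/E^\times\to \mathrm{Cl}(T)$. By class field theory we also view $r_\mu$ as a homomorphism on $\operatorname{Gal}(\bar F/E)$. Since $r_{\mu+\mu'}=r_\mu r_{\mu'}$, all the $r_\mu$ factor through one finite abelian extension $E'/E$.

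Let $w$ be a place of $F$ that splits completely in $E$, and let $\mathfrak w$ be a place of $E$ above it. Outside a finite set of $w$, the group $K_w$ is hyperspecial and its vertex lies in the apartment of the split torus $T_{F_w}$.

By the Cartan decomposition, a $K_w$-orbit $Z\subset G(F_w)o$ meets $T(F_w)o$ in $\{\mu(\varpi_w)o:\mu\in\Xi\}$ for a single $W$-orbit $\Xi\subset Y$. Every $W$-orbit arises in this way. The number $n_Z=|\Xi|$ does not depend on $T$, because $K_w$ is transitive on the apartments through its vertex.

**Lemma 2.2.** *Let $\delta\in\Gamma\cap T(F)$. Suppose that for some $n$ and every root $\alpha$ of $T$, the element $\alpha(\gamma)$ is an $\ell^n$-th power modulo $\mathfrak w$ and $\alpha(\delta)$ is not. Then, for $w$ outside a finite set depending only on $T$ and $K$,*
$$f_{[Z]c}(t)=\sum_{\mu\in\Xi}f_c\big(t\,r_\mu(\mathrm{Frob}_{\mathfrak w})\big)\qquad(t\in\mathrm{Cl}(T)).$$

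*Proof.* The left side is a sum over the $\gamma$-orbits in $tZ$. The points $t\mu(\varpi_w)o$ are fixed by $\gamma$, and they contribute the right side.

The element $\delta$ permutes the other $\gamma$-orbits. By (1), it preserves their contributions. Suppose $\delta^j$ preserves one of these orbits. Then some $\delta^j\gamma^{-i}$ fixes a point of $G(F_w)o$ outside $T(F_w)o$.

An element of $T(\mathcal O_w)$ on which no root is $1$ modulo $\mathfrak w$ has no such fixed point [Ti, 3.6.1]. So $\alpha(\delta)^j\equiv\alpha(\gamma)^i$ for some root $\alpha$, and the hypothesis forces $\ell\mid j$. The remaining contributions therefore come in groups of equal terms whose sizes are divisible by $\ell$. They sum to zero. ∎

**Proposition 2.3.** *There are a finite extension $L_0/F$ and an integer $\nu\geq1$ such that $c(\gamma,t^\nu o)=c(\gamma)$ for every $\gamma$ good over $L_0$, with centralizer $T$, and every $t\in T(\mathbb A_F^S)$.*

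*Proof.* **Choice of constants.** The group $\Gamma$ is finitely generated. By Lemma 2.1, choose good elements $\gamma_1,\dots,\gamma_r$ spanning $H_1(\Gamma,k)$, each good over the compositum of the splitting fields of its predecessors. Attach $T_i,E_i,E_i',\delta_i$ to $\gamma_i$ as above. Let $L_0/F$ be a finite Galois extension containing all the $E_i'$.

Put $n_0=[L_0:F]$ and $L=L_0(\mu_{\ell^\infty})$. Let $b$ be the order of the automorphism group of the root system. The $\ell$-adic cyclotomic character $\chi$ has open image. We can therefore choose a $b$-th power $\tau$ in $\operatorname{Gal}(\bar F/L_0)$ with $\chi(\tau)=1+j$ for a positive integer $j$.

Now let $\gamma_0=\gamma$ be good over $L_0$, with data $T_0=T$, $E$, $E'$, $\delta_0$. Since $[E:F]$ divides $b$, the element $\tau$ fixes $E$. Let $e$ be an idele of $E$ with $N_{E/F}(e)=1$.

**Construction of a Frobenius element.** The Artin symbol of $e$ is trivial on $E(\mu_{\ell^\infty})$. Lift it to $\operatorname{Gal}(\bar F/E)$, and let $\sigma_0$ be the $n_0$-th power of the lift. Then $\sigma_0$ fixes $LE$.

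For $\sigma$ fixing $LE$, let $\kappa_\sigma:(L_0E)^\times\to\mathbb Z_\ell(1)$ be its Kummer homomorphism. We have $\kappa_{\tau\sigma\tau^{-1}}=(1+j)\kappa_\sigma$. Hence
$$\sigma_1=\sigma_0^{1+j}\,\tau\sigma_0^{-1}\tau^{-1}$$
fixes $LE$, has $\kappa_{\sigma_1}=0$, and acts on $E'$ as the Artin symbol of $e^{jn_0}$.

Let $B\subset (L_0E)^\times$ be generated by all the root values $\alpha(\gamma_i)$ and $\alpha(\delta_i)$, for $0\le i\le r$. The Galois modules $X^*(T_i)_{\mathbb Q}$ are absolutely irreducible and pairwise non-isomorphic. Evaluation at $\gamma_i$ and at $\delta_i$ gives two linearly independent equivariant maps $X^*(T_i)_{\mathbb Q}\to\bar F^\times\otimes\mathbb Q$. By Schur's lemma, these maps identify $B\otimes\mathbb Q$ with $\bigoplus_iX^*(T_i)_{\mathbb Q}^{2}$.

By Kummer theory [Ri79], the map $\operatorname{Gal}(\bar F/LE')\to\operatorname{Hom}(B,\mathbb Z_\ell(1))$ has open image. So there is $\sigma_2$ fixing $LE'$ such that $\kappa_{\sigma_2}$ vanishes on every $\alpha(\gamma_i)$ and on no $\alpha(\delta_i)$.

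Put $\sigma=\sigma_1\sigma_2$. Choose $n$ such that no $\kappa_\sigma(\alpha(\delta_i))$ is divisible by $\ell^n$. Take a finite Galois extension of $F$ containing $L_0$, $E'$ and all $\ell^n$-th roots of elements of $B$. By Chebotarev's theorem, it has infinitely many primes with Frobenius $\sigma$. Choose one above a place $w$ outside the finitely many exceptions. Then Lemma 2.2 applies at $w$ to all of $\gamma_0,\dots,\gamma_r$.

**Conclusion.** For $i\ge1$, the element $\sigma$ fixes $E_i'$, so $([Z]c)(\gamma_i)=n_Zc(\gamma_i)$. These elements span $H_1(\Gamma,k)$. Hence $[Z]c=n_Zc$ for every $K_w$-orbit $Z$. Applying Lemma 2.2 to $\gamma_0$ now gives
$$\sum_{\mu\in\Xi}f_c\big(t\,r_\mu(e)^{jn_0}\big)=|\Xi|\,f_c(t)\tag{2}$$
for every $W$-orbit $\Xi\subset Y$ and every $t$.

Let the group ring $k[Y]$ act on functions on $\mathrm{Cl}(T)$, with $[\mu]$ acting as translation by $r_\mu(e)^{jn_0}$. By (2), $k[Y]^W$ acts on $f_c$ through the augmentation. The element $[\mu]$ is a root of $\prod_{s\in W}(x-[s\mu])$, whose coefficients lie in $k[Y]^W$. Hence $([\mu]-1)^{|W|}f_c=0$. With $q=\ell^{|W|}$, it follows that $f_c$ is invariant under $r_\mu(e)^{jn_0q}$.

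Finally, let $e_1$ be any idele of $E$ and let $\alpha$ be a root. Take $\mu=\alpha^\vee$ and $e=e_1/s(e_1)$, where $s\in\operatorname{Gal}(E/F)$ acts as the reflection in $\alpha$. Then $r_\mu(e)=r_{\alpha^\vee}(e_1)^2$.

The coroots generate $Y$, since $G$ is simply connected. So the elements $r_{\alpha^\vee}(e_1)$ generate the image of $N_{E/F}T(\mathbb A_E)$, which contains $\mathrm{Cl}(T)^b$. Thus $\nu=2bjn_0q$ works, and it does not depend on $\gamma$. ∎

### 2.3 End of the proof

**Part 1.** Let $v\notin S\cup\mathcal A$. Let $s\in G(F_v)$ be regular semisimple, with centralizer $T_s$. Put $a=s^\nu$ and $J=K_v\cap aK_va^{-1}$. The set
$$O=\{uyu^{-1}:\ u\in J,\ y\in T_s(F_v)\cap K_v\text{ regular}\}$$
is a nonempty open subset of $J$.

Suppose $\gamma$ is good over $L_0$ and equals $uyu^{-1}\in O$ in $G(F_v)$. Then $t=usu^{-1}$ centralizes $\gamma$, and $t^\nu o=ao$. Proposition 2.3 gives $c(\gamma,ao)=c(\gamma)$.

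So the homomorphism $c(\,\cdot\,,ao)-c$ vanishes at all elements good over $L_0$ in some coset of a congruence subgroup $\Gamma''$. By Lemma 2.1, applied to the cosets of its kernel in $\Gamma''$, it vanishes on the whole coset. It therefore vanishes on $\Gamma''$. Thus $a$ fixes the class of $c$ in $\operatorname{Hom}(C,k)$.

The elements $s^\nu$ generate a noncentral normal subgroup of $G(F_v)$, which must be all of $G(F_v)$. Hence $G(F_v)$ acts trivially on $\operatorname{Hom}(C,\mathbb F_\ell)$ for every $\ell$. A perfect group acting trivially on a submodule and on the quotient acts trivially on the module. By induction, $G(F_v)$ acts trivially on every $\operatorname{Hom}(C,\mathbb Z/\ell^n)$, and so on $C^{ab}$.

**Parts 2 and 3.** Write $\mathbf G=\mathbf G^\flat\times G_{\mathcal A}$ and $\mathcal E=\hat G/\overline{[C,C]}$. By part 1, the preimage $\mathcal E^\flat$ of $\mathbf G^\flat$ centralizes $C^{ab}$.

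The closed commutator subgroup $\mathcal N$ of $\mathcal E^\flat$ maps onto $\mathbf G^\flat$. So $\mathcal E/\mathcal N$ is a profinite group in which $G(F)$ is dense. By (MP) it equals $G_{\mathcal A}$. Thus $\mathcal E^\flat$ is topologically perfect.

If $g\in\mathcal E$ lies over $G_{\mathcal A}$, then $y\mapsto[g,y]$ is a continuous homomorphism $\mathcal E^\flat\to C^{ab}$, hence trivial. Therefore $C^{ab}$ is central in $\mathcal E$.

No nontrivial character of $C^{ab}$ extends to $\mathcal E$, because $C^{ab}\subset\mathcal N$. So pushing out $\mathcal E$ embeds the dual of $C^{ab}$ in the metaplectic kernel
$$M(S,G)=\ker\big(H^2(\mathbf G,\mathbb R/\mathbb Z)\to H^2(G(F),\mathbb R/\mathbb Z)\big).$$
By Prasad and Rapinchuk [PR96], this group is finite. For $\mathrm{SL}_1(D)$ its order divides $|\mu(F)|$, and it is trivial if $S$ contains a finite place at which $G$ is isotropic. ∎

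## 3. Cohomology at infinite level

Let $R=\mathbb Z[1/n]$ with $n>1$, and let $\mathcal M$ be finite or $\mathbb Q/\mathbb Z$. By the congruence subgroup theorem [Se70], $\bar H^1(R,\mathcal M)=0$.

Let $\Delta\subset\mathrm{GL}_2(\mathbb Q)$ be a subgroup containing some $\Gamma(R,N)$. Let $\hat\Delta$ be its completion for the topology in which these congruence subgroups form a basis at $1$. It is a locally profinite group.

The functor $V\mapsto\bigcup_NV^{\Gamma(R,N)}$, from $\Delta$-modules to discrete $\hat\Delta$-modules, has an exact left adjoint. This gives a spectral sequence $H^i(\hat\Delta,\bar H^j(R,\mathcal M))\Rightarrow H^{i+j}(\Delta,\mathcal M)$; compare [Hi]. We obtain an exact sequence, compatible with restriction and conjugation:
$$0\to H^2(\hat\Delta)\to H^2(\Delta)\to\bar H^2(R)^\Delta\xrightarrow{\ \partial\ }H^3(\hat\Delta)\to H^3(\Delta).\tag{3}$$

Put $\mathbb Z_N=\prod_{v\mid N}\mathbb Z_v$. Let $K(N)\subset\mathrm{SL}_2(\mathbb Z_N)$ be the principal congruence subgroup of level $N$.

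**Lemma 3.1.** *Let $\mathcal G$ be locally profinite. Let $\theta$ be an automorphism of $K(N)\times\mathcal G$ given by conjugation by an element of $\mathrm{SL}_2(\mathbb Z_N)\times\mathcal G$. For any $\alpha\in H^i(K(N)\times\mathcal G,k)$, the class $(\theta-1)\alpha$ vanishes on $K(N^j)\times\mathcal G$ for large $j$.*

*Proof.* We have $\varinjlim_jH^s(K(N^j),k)=0$ for $s>0$. By the Hochschild–Serre spectral sequence, $\varinjlim_jH^i(K(N^j)\times\mathcal G,k)=H^i(\mathcal G,k)$. On this group $\theta$ acts trivially. ∎

From now on $A=\mathbb Z[1/m]$, where $m$ has at least two distinct prime factors. We write
$$x(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\quad y(b)=\begin{pmatrix}1&0\\b&1\end{pmatrix},\quad h(u)=\begin{pmatrix}u&0\\0&u^{-1}\end{pmatrix},\quad d_u=\begin{pmatrix}u&0\\0&1\end{pmatrix},$$
and $h=h(m)\in\mathrm{SL}_2(A)$. Our aim is to prove that $(h-1)^4=0$ on $\bar H^2(A,k)$.

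## 4. Supersingular points

**Proposition 4.1.** *For every $c\in\bar H^2(A,k)$ there is a Galois number field $L$ such that $d_w$ fixes $(h-1)c$ for every prime $w$ that splits completely in $L$.*

*Proof.* Represent $c$ on $\Gamma=\Gamma(A,N)$ with $N\ge3$.

**Step 1: modular curves.** Let $\mathcal T$ be the product of the Bruhat–Tits trees at the primes dividing $m$. Let $Q\subset\mathcal T$ be the product of the standard edges. The cube $Q$ is a strict fundamental domain for $\Gamma$. The stabilizer $\Gamma_\sigma$ of a face $\sigma$ is a free group. It is the fundamental group of an open modular curve $Y_\sigma$.

For a system of vector spaces $V_\sigma$, with compatible maps $V_\sigma\to V_{\sigma'}$ for $\sigma\subset\sigma'$, let $\mathbb H^i(V_\bullet)$ be the cohomology of the cellular complex $\bigoplus_{\dim\sigma=i}V_\sigma$.

The spectral sequence for the action of $\Gamma$ on $\mathcal T$ has two rows. The bottom row computes the cohomology of $Q$, which is contractible. Therefore
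$$H^2(\Gamma,k)=\mathbb H^1\big(H^1(Y_\bullet,k)\big).\tag{4}$$

We use the standard models of these curves. The curve $Y_\sigma$ is the identity component of the modular curve of the following level in $\mathrm{GL}_2(\mathbb A_f)$. Away from $m$, take principal level $N$. At the primes dividing $m$, take the matrices of unit determinant that fix $\sigma$. The diagram $Y_\bullet$ is then defined over $\mathbb Z[1/mN,\mu_N]$, with smooth, geometrically connected fibres.

**Step 2: the field $L$.** The closure $\hat\Gamma$ is topologically finitely generated. So there is a multiple $N'$ of $N$, prime to $m$, such that every continuous homomorphism $\hat\Gamma\to k$ vanishes at level $N'$.

Choose a Galois number field $L\supset\mathbb Q(\mu_{4\ell mN'})$ such that $\operatorname{Gal}(\bar{\mathbb Q}/L)$ acts trivially on each of the finite groups $H^1(Y_{\sigma,\bar{\mathbb Q}},k)$. Let $w$ split completely in $L$, and fix a place of $\bar{\mathbb Q}$ above it.

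Put $\Gamma'=\Gamma\cap d_w^{-1}\Gamma d_w$. Its curves $Y'_\sigma$ are obtained by adding a $\Gamma_0(w)$-structure, and (4) holds for it too. Since $w\equiv1\pmod N$ and $d_w$ fixes $Q$, the two degeneracy maps $\pi_1,\pi_2:Y'_\bullet\to Y_\bullet$ are induced by the inclusion $\Gamma'\subset\Gamma$ and by conjugation by $d_w$. Put
$$c'=\pi_1^*c-\pi_2^*c\in H^2(\Gamma',k).$$
The matrices $h$ and $d_w$ commute. So it suffices to show that $(h-1)c'$ vanishes when $N$ is replaced by $N'$.

**Step 3: reduction modulo $w$.** We use the following facts from [DR, V.1 and VI.6]; see also [Ri90, §3].

The curve $Y'_{\sigma,\bar{\mathbb F}_w}$ is the union of two copies of $Y_{\sigma,\bar{\mathbb F}_w}$, crossing transversally at the set $\Sigma_\sigma$ of supersingular points. On the two copies, $(\pi_1,\pi_2)$ equals $(1,\mathrm{Fr})$ and $(\mathrm{Fr},1)$. The diamond operator of $w$ does not appear, because the scalar $w$ lies in the prime-to-$w$ level group.

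The cusps of $Y_\sigma$ and $Y'_\sigma$ form étale divisors in the smooth loci of their proper models. Hence, for both curves, mod $\ell$ cohomology over $\mathbb Z_w^{ur}$ agrees with that of the special fibre. For $Y_\sigma$ it also agrees with that of the geometric generic fibre.

Normalization gives an exact sequence
$$0\to k^{\Sigma_\sigma}/k\to H^1(Y'_{\sigma,\bar{\mathbb F}_w},k)\to H^1(Y_{\sigma,\bar{\mathbb F}_w},k)^2.$$
By the choice of $L$, $\mathrm{Fr}^*$ is the identity on $H^1(Y_{\sigma,\bar{\mathbb F}_w},k)$. So $\pi_1^*-\pi_2^*$ takes values in $k^{\Sigma_\sigma}/k$.

All of this is functorial in $\sigma$, and $\mathbb H^1(k^{\Sigma_\bullet}/k)=\mathbb H^1(k^{\Sigma_\bullet})$ since $Q$ is contractible. Passing to the generic fibre, we find that $c'$ lies in the image of a map
$$j_N:\mathbb H^1(k^{\Sigma_\bullet})\to H^2(\Gamma',k).$$
This map commutes with passage from $N$ to $N'$. It also commutes with the action of $\mathrm{SL}_2(\mathbb Z/N)$ on level structures. Conjugation by $h$ acts on the target through that finite group.

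**Step 4: the quaternion algebra.** Let $D$ be the quaternion algebra over $\mathbb Q$ ramified at $w$ and $\infty$. Let $\Lambda_N\subset\mathrm{SL}_1(D)$ be the $\{\infty,\,p\mid m\}$-congruence subgroup of principal level $N$.

By Deuring's description, the supersingular points in the identity component of the prime-to-$w$ modular tower form the $\mathrm{SL}_2(\mathbb A^w)$-set $\mathrm{SL}_1(D)\backslash\mathrm{SL}_2(\mathbb A^w)$. By strong approximation, $\Sigma_\sigma$ is therefore the set of cells of type $\sigma$ in $\Lambda_N\backslash\mathcal T$. Since $N\ge3$, the group $\Lambda_N$ acts freely on $\mathcal T$. Hence
$$\mathbb H^1(k^{\Sigma_\bullet})=\operatorname{Hom}(\Lambda_N,k),$$
with $\mathrm{SL}_2(\mathbb Z/N)=\Lambda_1/\Lambda_N$ acting by conjugation.

Write $c'=j_N(\kappa)$. Since $m$ has at least two prime factors, Theorem C(3) applies. It shows that $\kappa$ extends continuously to the closure of $\Lambda_N$. This closure is $\mathrm{SL}_1(D_w)\times\hat\Gamma^{w}$, where $\hat\Gamma^w$ is the prime-to-$w$ factor of $\hat\Gamma$.

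Conjugation by $g\in\Lambda_1$ is inner on the first factor. So $(g-1)\kappa$ is a character of $\hat\Gamma^w$, and it vanishes at level $N'$ by Step 2. Applying $j_{N'}$ shows that $(h-1)c'$ vanishes at level $N'$. ∎

## 5. Rings with many units

Fix a Galois number field $L$. Call a positive integer $M$ *admissible* if:

- it is divisible by $12$ and by the primes ramified in $L$;
- for each prime $v\mid M$, the group $1+M\mathbb Z_v$ consists of local norms from $L$.

Admissible integers exist, and their multiples are admissible.

Let $\mathcal P_M$ be the set of primes that split completely in $L(\mu_M)$, and let $U_M\subset\mathbb Q_{>0}$ be the group they generate. Put
$$R_M=\mathbb Z[\mathcal P_M^{-1}],\qquad \Delta_M=\Gamma(R_M,M)\rtimes\{d_u:u\in U_M\}.$$
The group $U_M$ consists exactly of the units of $R_M$ congruent to $1$ modulo $M$.

We use the following special case of [Mat, Theorem 1.1].

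**Theorem (Matthiesen).** *Let $L'\ne\mathbb Q$ be a number field, and let $f_1,\dots,f_r$ be pairwise non-proportional integral binary linear forms. Let $\Sigma$ be a finite set of primes containing all primes below a bound depending on these data. Suppose $\xi_1\in\mathbb Z^2$ makes every $f_i(\xi_1)$ positive and a local integral norm from $L'$ at each prime of $\Sigma$. Then there is $\xi\in\mathbb Z^2$, arbitrarily close to $\xi_1$ at $\Sigma$, such that every $f_i(\xi)$ is positive, squarefree outside $\Sigma$, and the norm of an integer of $L'$.*

**Lemma 5.1.** *Let $M$ be admissible. Let $f_1,\dots,f_r$, with $r\le4$, be binary linear forms over $R_M$, each with unimodular coefficients. Suppose they are all positive at some real point, and all congruent to $1$ modulo $M$ at some $\xi_0\in\mathbb Z^2$. Then there is $\xi\equiv\xi_0\pmod M$ in $\mathbb Z^2$ with $f_i(\xi)\in U_M$ for all $i$.*

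*Proof.* Scale the forms by elements of $U_M$ to make them primitive and integral. Proportional forms are then equal, and we discard repetitions.

Put $L'=L(\mu_M)$, and take $\Sigma$ large and containing the primes dividing $M$. For $v\mid M$, elements of $1+M\mathbb Z_v$ are local norms from $L$ and from the abelian field $\mathbb Q(\mu_M)$. By local class field theory they are local norms from $L'$.

The other primes $v\in\Sigma$ are unramified in $L'$ and at least $5$. At such a prime, some residue class makes all the $f_i$ units, and units are local norms.

Choose $\xi_1\equiv\xi_0\pmod M$ in these residue classes and in the open cone where all $f_i>0$. Apply Matthiesen's theorem. Each prime factor of $f_i(\xi)$ lies outside $\Sigma$ and divides an integral norm exactly once. It therefore splits completely in the Galois field $L'$. ∎

Let $\varepsilon$ be the class, reduced modulo $\ell$, of the universal covering of $\mathrm{SL}_2(\mathbb R)$.

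**Proposition 5.2.** *Let $M_1$ be admissible. Suppose $z\in H^2(\Delta_{M_1},k)$ vanishes on the diagonal subgroup. Then for some multiple $M'$ of $M_1$, the restriction of $z$ to $\Gamma(R_{M'},M')$ is a multiple of $\varepsilon$.*

*Proof.* Let $\tilde\Delta$ be the central extension defined by $z$. Write $[\lambda]$ for the central element given by $\lambda\in k$. Put $M=\ell M_1$, $R=R_M$ and $U=U_M$.

**Step 1: lifts.** A splitting over the diagonal subgroup gives homomorphic lifts $\tilde h(u)$ and $\tilde d_u$, which commute with one another.

The preimage of $x(M_1R)$ is abelian, because $R$ is locally cyclic. For $a\in MR$, let $\tilde x(a)$ be the $\ell$-th power of any lift of $x(a/\ell)$. This is independent of the lift, additive in $a$, and equivariant under diagonal conjugation. Define $\tilde y(b)$ in the same way.

For $a,b\in MR$ with $u=1+ab\in U$, define $f(a,b)\in k$ by
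$$\tilde x(a)\tilde y(b)=[f(a,b)]\;\tilde y(b/u)\,\tilde h(u)\,\tilde x(a/u).\tag{5}$$
Conjugating by $\tilde d_t$ gives
$$f(ta,b/t)=f(a,b)\qquad(t\in U).\tag{6}$$
Expanding $\tilde x(a)\tilde y(b)\tilde y(b')$ and $\tilde x(a')\tilde x(a)\tilde y(b)$ in two ways gives
$$f(a,b+b')=f(a,b)+f(a/u,b'),\qquad f(a+a',b)=f(a,b)+f(a',b/u),$$
whenever $f(a,b)$ and the left side are defined. Together with (6), these identities show that
$$\phi_a(u)=f\Big(a,\frac{u-1}a\Big)\ \text{ on }U\cap(1+aMR),\qquad\psi(u)=f\Big(\frac{u-1}M,M\Big)\ \text{ on }U\cap(1+M^2R)$$
are homomorphisms. Here $a\neq 0$.

**Step 2: $f(a,b)=\psi(1+ab)$ when $b\in M^2R$.** We may assume $a\ne0$. Put $u=1+ab$, and consider the four forms
$$X,\qquad Y,\qquad Y+aMX,\qquad uX+(b/M)Y.$$
They are congruent to $1$ modulo $M$ at $(1,1)$.

They are also simultaneously positive somewhere. If $a>0$, take $Y=1$ and $X$ large. If $a<0$, take $Y=1$ and $X$ slightly less than $-1/(aM)$; the last form is then close to $-1/(aM)>0$.

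Lemma 5.1 gives $t=X/Y\in U$ such that $u_1=1+aMt$ and $t'=ut+b/M$ both lie in $U$. We have $uu_1=1+aMt'$. By (6), $f(a,Mt)=\psi(u_1)$ and $f(a,Mt')=\psi(uu_1)$. Therefore
$$f(a,b)=\phi_a(u)=\phi_a(uu_1)-\phi_a(u_1)=\psi(uu_1)-\psi(u_1)=\psi(u).$$

**Step 3: a section on the big cell.** Put $M'=M^2$ and $\Gamma=\Gamma(R_{M'},M')$. For $u\in U_{M'}$, replace $\tilde h(u)$ by $[\psi(u)]\tilde h(u)$. By Step 2, relation (5) now holds at level $M'$ with $f=0$.

Let $\Omega=\{g\in\Gamma:g_{11}\in U_{M'}\}$. Each $g\in\Omega$ is uniquely of the form $y(b)h(u)x(a)$. Put $s(g)=\tilde y(b)\tilde h(u)\tilde x(a)$. Relation (5) gives
$$s(gg')=s(g)s(g')\qquad\text{whenever }g,g',gg'\in\Omega.\tag{7}$$

**Step 4: extension of the section.** Let $B\subset\Omega$ be the lower triangular subgroup of $\Gamma$. Let $V=\{g\in\mathrm{SL}_2(\mathbb R):g_{11}>0\}$.

For any $g_1,g_2\in\Gamma\cap V$ there is $\beta\in B$ with $g_1\beta,g_2\beta\in\Omega$. To find its first column, apply Lemma 5.1 to the form $X$ and the first rows of $g_1,g_2$, with $\xi_0=(1,0)$.

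For $g\in\Gamma\cap V$, define $s(g)=s(g\beta)s(\beta)^{-1}$, where $\beta\in B$ and $g\beta\in\Omega$. By (7), this does not depend on $\beta$.

Suppose $g,g',gg'\in\Gamma\cap V$. Choose $\beta$ with $g'\beta,gg'\beta\in\Omega$, and write $g'\beta=\beta'x(a)$ with $\beta'\in B$. Then $g\beta'\in\Omega$, and
$$s(gg')=s(g\beta')\,\tilde x(a)\,s(\beta)^{-1}=s(g)\,s(\beta')\,\tilde x(a)\,s(\beta)^{-1}=s(g)s(g').$$
Thus $s$ is a local homomorphism for the real topology.

Let $\Gamma^\sharp$ be the preimage of $\Gamma$ in the universal cover of $\mathrm{SL}_2(\mathbb R)$. It is a dense subgroup. Apply Macbeath's presentation theorem [Mac] to the translates of a small connected open neighbourhood of $1$. It shows that $\Gamma^\sharp$ is generated by its elements near $1$, with defining relations of the form $g\cdot g'=gg'$ among such elements.

So $s$ induces a homomorphism $\Gamma^\sharp\to\tilde\Delta$ over $\Gamma$. This exhibits $z|_\Gamma$ as a pushout of the extension $\mathbb Z\to\Gamma^\sharp\to\Gamma$. ∎

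## 6. Proof of Theorem B

Let $c\in\bar H^2(A,k)$ and put $c_i=(h-1)^ic$. Choose $N$ such that $\Gamma(A,N)$ fixes $c_1$, with $4\mid N$ if $N$ is even. Take $L$ from Proposition 4.1, enlarged to contain $\mu_{4mN^2}$. Let $\mathcal P$ be the set of primes that split completely in $L$.

**Step 1: $c_2$ extends to a large group.** The class $c_1$ is fixed by the group $\Delta$ generated by $\Gamma(A,N)$ and the $d_w$ for $w\in\mathcal P$. The group $\mathrm{SL}_2(\mathbb Q_w)$ is generated by $\mathrm{SL}_2(\mathbb Z_w)$ and its conjugate by $d_w$. Strong approximation therefore gives
$$\Delta=\Gamma(A[\mathcal P^{-1}],N)\rtimes\{d_u:u\in\langle\mathcal P\rangle\}.$$

Form $\hat\Delta$ with $R=A$. Each $u\in\langle\mathcal P\rangle$ has a unique square root in $1+N\mathbb Z_N$. So the map $g\mapsto g_N/\sqrt{\det g}$, where $g_N$ is the component at the primes dividing $N$, retracts $\hat\Delta$ onto $K(N)$. Its kernel $\mathcal G$ centralizes $\mathrm{SL}_2(\mathbb Z_N)$. Thus $\hat\Delta=K(N)\times\mathcal G$, and $h$ acts on it as in Lemma 3.1.

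By that lemma, $\partial c_2=(h-1)\partial c_1$ vanishes on $K(N_1)\times\mathcal G$ for some power $N_1$ of $N$. Let $\Delta_1\subset\Delta$ be the corresponding subgroup. It is normalized by $h$. By (3), $c_2$ is the image of some $z_2\in H^2(\Delta_1,k)$.

**Step 2: $c_4=0$.** The class $z_3=(h-1)z_2$ vanishes on the diagonal subgroup of $\Delta_1$, because $h$ centralizes that subgroup. For admissible $M_1$ divisible by $mN_1^2$, we have $\Delta_{M_1}\subset\Delta_1$. By Proposition 5.2, $z_3-\lambda\varepsilon$ vanishes on $\Gamma(R_{M'},M')$ for some $M'$ and some $\lambda\in k$.

Choose $w\in\mathcal P_{M'}$ and put $\Delta_2=\Gamma(A[1/w],N_1)\subset\Delta_1$. The restriction of $z_3-\lambda\varepsilon$ to $\Delta_2$ maps to zero in $\bar H^2(\mathbb Z[1/w],k)$. Apply (3) with $R=\mathbb Z[1/w]$. It shows that this restriction comes from a continuous class on
$$K(N_1)\times\prod_{p\mid m}\mathrm{SL}_2(\mathbb Q_p)\times\prod_{v\nmid mNw}\mathrm{SL}_2(\mathbb Z_v).$$
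Since $h$ fixes $\varepsilon$, Lemma 3.1 shows that $(h-1)z_3$ vanishes on some $\Gamma(A,N_1^j)$. Hence $c_4=0$.

**Step 3: conclusion.** We have shown that $(h-1)^4=0$ on $\bar H^2(A,\mathbb F_\ell)$. So $h^{\ell^2}$ acts trivially. The only noncentral normal subgroup of $\mathrm{SL}_2(\mathbb Q)$ is the whole group, so $\mathrm{SL}_2(\mathbb Q)$ acts trivially.

The same follows for finite $\mathcal M$ by induction on its order, using the long exact sequence and the perfectness of $\mathrm{SL}_2(\mathbb Q)$. It follows for $\mathbb Q/\mathbb Z$ by passing to the limit, since the groups $\Gamma(A,N)$ have finitely generated homology.

Finally, a finite index subgroup $\Gamma$ is a congruence subgroup. Compare (3) for $\Delta=\mathrm{SL}_2(\mathbb Q)$ and for $\Delta=\Gamma$. The restriction map is now the identity on the middle term $\bar H^2(A,\mathcal M)$. The usual Mayer–Vietoris diagram chase gives the stated exact sequence. ∎

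## 7. Proof of Theorem A

In this section cohomology has coefficients in $\mathbb Q/\mathbb Z$, so it is dual to integral homology. Recall that $H^2(\mathrm{SL}_2(\mathbb Z))=0$. Let $I\subset\mathrm{SL}_2(\mathbb Z_2)$ be the closure of $\Gamma_0(2)\subset\mathrm{SL}_2(\mathbb Z)$. It is a pro-$2$ group of index $3$.

**Lemma 7.1.** *The restriction $H^2(I)\to H^2(\Gamma_0(2))$ is injective, and $H^2(\mathrm{SL}_2(\mathbb Z_2))=0$.*

*Proof.* Let $\iota=\begin{pmatrix}1&-1\\2&-1\end{pmatrix}$, so that $\iota^2=-1$. The group $\Gamma_0(2)/\pm1$ is the free product of the cyclic groups generated by $x(1)$ and $\iota$. Hence $\Gamma_0(2)=P_0\rtimes\langle\iota\rangle$, where $P_0$ is free on $x(1)$ and $\iota x(1)\iota^{-1}$.

The group $P_0$ is the subgroup of $\Gamma_0(4)$ defined by $g_{11}\equiv1+g_{21}/2\pmod4$. So $I=P\rtimes\langle\iota\rangle$, where $P$ is the closure of $P_0$. The pro-$2$ group $P$ does not contain $-1$, so it is torsion-free.

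We claim that $P^{ab}=P_0^{ab}/8$. Identify $P_0$ with $\Gamma_0(4)/\pm1$, which is generated by $x(1)$ and $y(4)$. Conjugation by $h(5)$ shows that $8$ kills $P^{ab}$.

For the other direction, conjugate $\Gamma_0(4)$ to $\Gamma(2)$. The maximal abelian cover of $Y(2)$ of exponent $8$ is obtained by adjoining $\lambda^{1/8}$ and $(1-\lambda)^{1/8}$, where $\lambda$ is Legendre's function. Up to constants these are
$$\eta(\tau/2)\eta(2\tau)^2/\eta(\tau)^3\qquad\text{and}\qquad\eta(\tau/2)^2\eta(2\tau)/\eta(\tau)^3.$$
So this cover is a congruence cover. Its level is a power of $2$, because $\mathrm{SL}_2(\mathbb Z_v)^{ab}$ has odd order for odd $v$. This proves the claim.

By Lazard and Serre [La, Se65], $P$ is a Poincaré duality group of dimension $3$. Hence $\dim H^2(P,\mathbb F_2)=\dim H^1(P,\mathbb F_2)=2$. Since $P^{ab}\cong(\mathbb Z/8)^2$, the universal coefficient theorem gives $H_2(P,\mathbb Z_2)=0$.

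The Hochschild–Serre spectral sequence now shows that $H_2(I,\mathbb Z_2)$ is a quotient of $H_1(\langle\iota\rangle,P^{ab})$. By Shapiro's lemma this is $H_1(\{\pm1\},\mathbb Z/8)$. The corresponding term $H_1(\{\pm1\},\mathbb Z)$ for $\Gamma_0(2)$ maps onto it. Dualizing gives the first assertion.

The $2$-part of $H^2(\mathrm{SL}_2(\mathbb Z_2))$ injects into $H^2(I)$, hence into $H^2(\Gamma_0(2))$. This map factors through $H^2(\mathrm{SL}_2(\mathbb Z))=0$. The odd part equals that of $H^2(S_3)$, which is also zero. ∎

Let $\mathcal K_m$ be the kernel of $K_2(2,\mathbb Q)\to\bigoplus_{v\nmid m}\mu(\mathbb Q_v)$, and put $\Gamma=\mathrm{SL}_2(A)$.

**The image of $H_2(\Gamma,\mathbb Z)$ is $\mathcal K_m$.** We use two results of Moore [Mo]. The extension of $\mathrm{SL}_2(\mathbb Q_v)$ defined by the Hilbert symbol splits over $\mathrm{SL}_2(\mathbb Z_v)$ for odd $v$. Also, a character of $K_2(2,\mathbb Q)$ that comes from $H^2(\mathrm{SL}_2(\mathbb A^m))$ factors through the Hilbert symbols at the primes $v\nmid m$.

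The first result, together with Lemma 7.1 for $v=2$, shows that the image lies in $\mathcal K_m$. Conversely, by (3), a character of $K_2(2,\mathbb Q)$ that kills the image comes from $H^2(\mathrm{SL}_2(\mathbb A^m))$. By the second result it kills $\mathcal K_m$. So the image is exactly $\mathcal K_m$.

**The structure of $\mathcal K_m$.** The real symbol and the tame symbols identify $K_2(2,\mathbb Q)$ with $\mathbb Z\oplus\bigoplus_{p\text{ odd}}\mathbb F_p^\times$ [Hu, §6]. By quadratic reciprocity, the $2$-adic Hilbert symbol becomes
$$(n,(a_p))\mapsto(-1)^n\prod_p\Big(\frac{a_p}p\Big).$$
So $\mathcal K_m$ is finitely generated of rank one, with the torsion subgroup stated in Theorem A.

**Injectivity for even $m$.** By [MRV, Theorem A(i)], $H_2(\Gamma,\mathbb Z)$ is abstractly isomorphic to $\mathbb Z\oplus\bigoplus_{p\mid m}\mathbb F_p^\times\cong\mathcal K_m$. A surjection between isomorphic finitely generated abelian groups is injective.

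**Injectivity for odd $m$.** By the even case, it suffices to show that every $c\in H^2(\Gamma)$ extends to $\mathrm{SL}_2(A[1/2])$. We have
$$\mathrm{SL}_2(A[1/2])=\Gamma*_{\Gamma_0}\Gamma^*,\qquad\Gamma^*=d_2^{-1}\Gamma d_2,\qquad\Gamma_0=\Gamma\cap\Gamma^*.$$
Put $K=\prod_{v\nmid2m}\mathrm{SL}_2(\mathbb Z_v)$. The closures of $\Gamma_0$ and $\Gamma^*$ are $I\times K$ and $J\times K$, where $J\cong\mathrm{SL}_2(\mathbb Z_2)$.

By Theorem B, the image $\bar c\in\bar H^2(A)$ of $c$ is fixed by $\Gamma^*$. Its obstruction $\alpha=\partial\bar c\in H^3(J\times K)$ vanishes on $\Gamma^*$, by (3). It also vanishes on the index $3$ subgroup $I\times K$, because $\bar c$ comes from $H^2(\Gamma_0)$. In particular $3\alpha=0$.

The $3$-part of $H^3(J\times K)$ is that of $H^3(S_3)\oplus H^3(K)$. The second component of $\alpha$ is zero, since $\alpha$ vanishes on $K$. The first component is then detected on a subgroup of order $3$ in $\Gamma^*$, so it is zero too. Thus $\alpha=0$, and $\bar c$ is the image of some $c^*\in H^2(\Gamma^*)$.

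By (3), the restriction of $c-c^*$ to $\Gamma_0$ comes from $H^2(I\times K)$. This group is $H^2(I)\oplus H^2(K)$, because $K^{ab}$ has odd order. After changing $c^*$ by a class from $K$, we may assume that the difference comes from some $\theta\in H^2(I)$.

The group $\Gamma_0(2)$ lies in a copy of $\mathrm{SL}_2(\mathbb Z)$ in each of $\Gamma$ and $\Gamma^*$. So both $c$ and $c^*$ vanish on it. Lemma 7.1 gives $\theta=0$.

Thus $c$ and $c^*$ agree on $\Gamma_0$. By the Mayer–Vietoris sequence, $c$ extends to $\mathrm{SL}_2(A[1/2])$. ∎

## References

[AN] A. Adem, N. Naffah, *On the cohomology of $SL_2(\mathbb Z[1/p])$*, LMS Lecture Note Ser. 252 (1998), 1–9.

[APRV] P. Amorim, I. Picinini, B. Ramos, T. Verissimo, *The Schur multiplier of $SL_2$ and Dedekind zeta-functions over $S$-integers*, arXiv:2609.28677.

[BFG] D. Blasius, J. Franke, F. Grunewald, *Cohomology of $S$-arithmetic subgroups in the number field case*, Invent. Math. 116 (1994).

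[CV] F. Calegari, A. Venkatesh, *A torsion Jacquet–Langlands correspondence*, arXiv:1212.3847.

[DR] P. Deligne, M. Rapoport, *Les schémas de modules de courbes elliptiques*, Lecture Notes in Math. 349 (1973).

[DT] F. Diamond, R. Taylor, *Non-optimal levels of mod $l$ modular representations*, Invent. Math. 115 (1994).

[Hi] R. Hill, *Non-residually finite extensions of arithmetic groups*, arXiv:1807.11449.

[Hu] K. Hutchinson, *The second homology of $SL_2$ of $S$-integers*, J. Number Theory 159 (2016).

[La] M. Lazard, *Groupes analytiques $p$-adiques*, Publ. Math. IHÉS 26 (1965).

[Mac] A. M. Macbeath, *Groups of homeomorphisms of a simply connected space*, Ann. of Math. 79 (1964).

[Mar] G. Margulis, *On the multiplicative group of a quaternion algebra over a global field*, Soviet Math. Dokl. 21 (1980).

[Mat] L. Matthiesen, *On the square-free representation function of a norm form and nilsequences*, J. Inst. Math. Jussieu 17 (2018); arXiv:1409.5028.

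[Mo] C. Moore, *Group extensions of $p$-adic and adelic linear groups*, Publ. Math. IHÉS 35 (1968).

[MRV] B. Mirzaii, B. Ramos, T. Verissimo, *The second integral homology of $SL_2(\mathbb Z[1/n])$*, arXiv:2503.12190.

[MS] J. Manning, J. Shotton, *Ihara's lemma for Shimura curves over totally real fields via patching*, arXiv:1907.06043.

[OAI] OpenAI, *The Margulis–Platonov conjecture over number fields*, preprint (2026), github.com/openai/math.

[PlR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.

[PR96] G. Prasad, A. Rapinchuk, *Computation of the metaplectic kernel*, Publ. Math. IHÉS 84 (1996).

[PR09] G. Prasad, A. Rapinchuk, *Weakly commensurable arithmetic groups and isospectral locally symmetric spaces*, Publ. Math. IHÉS 109 (2009).

[Ra] A. Rapinchuk, *The congruence subgroup property for $S$-arithmetic subgroups of simple algebraic groups when $S$ has positive Dirichlet density*, arXiv:2603.27472.

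[Ri79] K. Ribet, *Kummer theory on extensions of abelian varieties by tori*, Duke Math. J. 46 (1979).

[Ri90] K. Ribet, *On modular representations of $\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$ arising from modular forms*, Invent. Math. 100 (1990).

[Se65] J.-P. Serre, *Sur la dimension cohomologique des groupes profinis*, Topology 3 (1965).

[Se70] J.-P. Serre, *Le problème des groupes de congruence pour $SL_2$*, Ann. of Math. 92 (1970).

[Ti] J. Tits, *Reductive groups over local fields*, Proc. Sympos. Pure Math. 33, part 1 (1979).

[TV] D. Treumann, A. Venkatesh, *Functoriality, Smith theory, and the Brauer homomorphism*, Ann. of Math. 183 (2016).
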